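\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Wcal}{\mathcal W}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Flag}{Flag}
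\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{A dimension formula for mod $p$ automorphic forms in all cohomological degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an asymptotic formula for the dimension of each coherent cohomology group of each automorphic vector bundle on a Hodge-type Shimura variety modulo an odd prime $p$ of good reduction. The main term is the limit of the corresponding quantities for an explicit sequence of rational varieties, the first of which is the compact dual. The convergence is exponentially fast. For Siegel modular varieties and large $p$, we evaluate the main term in degree zero in closed form, to leading order in $1/p$, in the strip of weights where forms mod $p$ outnumber complex forms. The proof of the general formula rests on a normal form with small poles for Frobenius on the $\mu$-ordinary locus.
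\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the number of automorphic forms, and of higher coherent cohomology classes, on a Shimura variety in characteristic $p$. The Cone Conjecture of Goldring--Koskivirta \cite{GK1} predicts which weights carry nonzero forms, up to multiples. For Hilbert modular varieties, these are the weights in the cone spanned by the partial Hasse invariants (\cite{GK1,DK}). For Siegel modular varieties, Koskivirta \cite{Ko} identified them with the cone attached to the stack of $G$-zips. These results concern degree zero, and they do not say how many forms there are.

Euler characteristics are governed by the proportionality principle of Hirzebruch and Mumford \cite{Mu}, recovered in characteristic $p$ by van der Geer \cite{vdG} and Wedhorn--Ziegler \cite{WZ}. This gives dimensions when all cohomology groups but one vanish, as in the ranges found by Lan--Suh \cite{LS} and Alexandre \cite{Al}. However, the forms peculiar to characteristic $p$ are accompanied by higher cohomology, and the Euler characteristic does not count them. We prove a formula for each cohomology group separately, valid for all weights at a fixed prime.

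We now state the results. Let $k=\overline\FF_p$, and let $S$ be the special fiber over $k$ of a smooth projective toroidal compactification of a Hodge-type Shimura variety with hyperspecial level at $p$. We assume $p>2$, except in the Siegel case; this is only needed to quote the results recalled in section \ref{sec-shimura}. Let $(G,\mu)$ be the associated reductive $\ZZ_p$-group and cocharacter, $T$ a maximal torus and $L$ the centralizer of $\mu$. Put $d=\dim S$ and let $N$ be the number of positive roots of $G$. Write $\Omega$ for the Hodge bundle, $\omega=\det\Omega$, and $\Vcal(\lambda)$ for the canonical extension of the automorphic vector bundle of weight $\lambda$.

To $(G,\mu)$ we attach rational projective varieties $Y_1,Y_2,\dots$ of dimension $d$, defined up to perfection, each endowed with an $L$-torsor. In the Siegel case of genus $g$, they are as follows. For a symmetric $g\times g$ matrix $Z$ over a perfect field $K$, consider the chain of lattices
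\[
M_j=\bigl\{(x,y)\in W(K)^g\oplus W(K)^g \ \big|\ y\equiv ([Z]+p[Z^{p}]+p^2[Z^{p^2}]+\cdots)\,x \bmod p^j\bigr\},\quad 0\le j\le n,
\]
where powers and Teichm\"uller lifts are taken entry by entry. Then $Y_n$ is the closure of this family in the space of lattice chains, and $M_{n-1}/M_n$ plays the role of $\Omega$. In particular $Y_1$ is the Lagrangian Grassmannian. For $L$-dominant $\lambda$, put
\[
D^i(Y_n,\lambda)=\frac{1}{(\omega^d)_{Y_n}}\ \lim_{r\to\infty}\frac{\dim H^i(Y_n,\Vcal(p^r\lambda))}{p^{rN}}.
\]
This is the restriction of a continuous function on $X^*(T)_\RR$, defined in section \ref{sec-D}. Our main result is the following.

\begin{thm1}
For large $n$ one has $(\omega^d)_{Y_n}>0$. For each $i\ge0$, the functions $D^i(Y_n,\cdot)$ converge to a continuous function $D^i_{G,\mu}$, and there is a constant $C$ such that
\[
|D^i_{G,\mu}(\lambda)-D^i(Y_n,\lambda)|\le C\,np^{-n}|\lambda|^N
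\]
for all large $n$ and all $\lambda$. Uniformly over all nonzero $L$-dominant weights $\lambda$, one has
\[
\dim H^i(S,\Vcal(\lambda))=(\omega^d)_S\cdot D^i_{G,\mu}(\lambda)+O(|\lambda|^{N-1}).
\]
\end{thm1}

Thus the leading term of every coherent cohomology group is computed from $(G,\mu)$ alone. The set where $D^0_{G,\mu}>0$ is the interior of the cone which appears in the Cone Conjecture (Remark \ref{rmk-cone}).

The function $D^i_{G,\mu}$ is given as a limit, and we do not know a closed expression for it in general. We do obtain one, to leading order in $1/p$, across the wall where complex Siegel modular forms cease to exist. Write Siegel weights classically as $k_1\ge\dots\ge k_g$ (this is $(-k_g,\dots,-k_1)$ in \cite{Ko}), and write $D^0_p$ for $D^0_{G,\mu}$. Over $\CC$, the function corresponding to $D^0_p$ vanishes for $k_g\le0$. For $k_g>0$ it is the polynomial
\[
D_\CC(\lambda)=\gamma_g\prod_i k_i\prod_{i<j}(k_i^2-k_j^2),
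\]
namely the leading term of Weyl's dimension formula for $\Sp_{2g}$, divided by the degree of the Lagrangian Grassmannian.

\begin{thm2}
Let $g\ge2$ and $\lambda_0=(k_1,\dots,k_{g-1},0)$, with integers $k_1>\dots>k_{g-1}>0$. Let $\nu$ be the limiting distribution of $\chi_g/m$ as $m\to\infty$, where $\chi$ runs with multiplicity through the weights of the irreducible representation of $\Sp_{2g}(\CC)$ of highest weight $m\lambda_0$. Then for every $\kappa\in\RR$,
\[
\lim_{p\to\infty}\ p\,D^0_p\Bigl(k_1,\dots,k_{g-1},\frac{\kappa}{p}\Bigr)=\frac{\partial D_\CC}{\partial k_g}(\lambda_0)\int\max(\kappa+s,0)\,d\nu(s).
\]
\end{thm2}

Here $\nu$ is a Duistermaat--Heckman measure. It is absolutely continuous and symmetric, with support $[-k_1,k_1]$. Over $\CC$, the integral would be replaced by $\max(\kappa,0)$. Hence, to this order, there are more forms in characteristic $p$ exactly when $|\kappa|<k_1$.

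We briefly describe the proof of Theorem 1. Over an algebraic closure of the function field of a component $X$ of $S$, Frobenius can be written as $\mu(p)$. The $n$-th Witt coordinate of the required change of basis may have poles of order about $p^n$. We show that if Frobenius is also allowed one Teichm\"uller coordinate $Z$ in the unipotent direction, then poles of order $O(n)$ suffice. On the other hand, the $n$-th iterate of Frobenius detects the $p^n$-th Frobenius twist of $\Omega$. The comparison of these two rates gives our main ingredient.

\begin{thm3}
Let $X$ be the perfection of a connected component of $S$. There exist a generically finite cover $X_1\to X$ and an effective ample divisor $\Delta$ on $X_1$ with the following property. For every $n\ge1$, there are a generically finite cover $X'\to X_1$, a morphism $\varphi\colon X'\to Y_n$, and an isomorphism between the two $L$-torsors at the generic point of $X'$, under which
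\[
\Omega(-np^{-n}\Delta)\subset\varphi^*\Omega_{Y_n}\subset\Omega(np^{-n}\Delta).
\]
\end{thm3}

Here $\Omega_{Y_n}$ denotes the Hodge bundle $M_{n-1}/M_n$ of $Y_n$. One may view $\varphi$ as an approximate analogue on the special fiber of the Hodge--Tate period map \cite{Sc}. The normal form resembles the cross-sections of Steinberg and He--Lusztig \cite{HL}; the point here is the bound on the poles. Theorem 2 is proved by a separate argument, which uses intersection theory and the smoothness of the map to the stack of $G$-zips.

\subsection*{Outline of the paper}
Section 2 contains estimates for the cohomology of line bundles in characteristic $p$. In section 3 we define the varieties $Y_n$ and recall what we need on Shimura varieties. Section 4 establishes the normal form and Theorem 3. Theorems 1 and 2 are proved in the last section.

\section{Asymptotic cohomology}

Varieties are integral and projective over $k$. We write line bundles additively and put $h^\bullet=\sum_ih^i$. The results of this section are variants of estimates of K\"uronya \cite{Ku} and of Burgos Gil--Gubler--Jell--K\"unnemann--Martin \cite{BG}. The limit along powers of $p$ is modeled on Monsky's treatment of Hilbert--Kunz functions \cite{Mo}.

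\subsection{A uniform bound}

\begin{lemma}\label{lem-bound}
Let $\Fcal$ be a coherent sheaf on a variety, with support of dimension at most $e$. Let $P_1,\dots,P_s$ be nef line bundles, let $t_j>0$ be real numbers and put $H=\sum t_jP_j$. Uniformly for integers $|a_j|\le t_jm$, one has
\[
h^\bullet\bigl(\Fcal(\textstyle\sum a_jP_j)\bigr)\le (H^e\cdot\Fcal)\,m^e+o(m^e).
\]
\end{lemma}

\begin{proof}
Assume first that the $P_j$ are very ample, and use induction on $e$, the case $e=0$ being clear. Choose $E_j\in|P_j|$ containing no associated point of $\Fcal$. Changing $a_j$ by $1$ changes $h^\bullet$ by at most $h^\bullet$ of a twist of $\Fcal|_{E_j}$. By induction, this is at most $(H^{e-1}\cdot P_j\cdot\Fcal)m^{e-1}+o(m^{e-1})$. One reaches $(a_j)$ from $0$ in at most $t_jm$ steps in each direction $j$, which gives the bound.

In general, fix an ample $A$ and $q\ge1$. Choose $r$ such that $rA$ and all $r(qP_j+A)$ are very ample. Writing $a_j=rqb_j+c_j$ with $0\le c_j<rq$, we have
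\[
\textstyle\sum a_jP_j=\sum b_j\,r(qP_j+A)-(\sum b_j)\,rA+\sum c_jP_j.
\]
Apply the first case to the finitely many sheaves $\Fcal(\sum c_jP_j)$. We obtain the bound with $H+2q^{-1}(\sum t_j)A$ in place of $H$. Now let $q\to\infty$.
\end{proof}

In particular $h^\bullet(\Fcal(F))=O(|F|^e)$, when $F\neq0$ runs through a finitely generated free abelian group mapping to the Picard group. In the next subsection, $F$ runs through such a group.

\subsection{Limits along powers of $p$}\label{sec-limit}
Let $f\colon Y'\to Y$ be a generically finite surjective morphism of varieties of dimension $N\ge1$. We call such a morphism a \emph{cover}. The sheaves $R^jf_*\Ocal$, $j>0$, have support of dimension less than $N$. Identify the generic fibers of $f_*\Ocal$ and $\Ocal^{\deg f}$. The quotient of each of these sheaves by their intersection also has support of dimension less than $N$. Lemma \ref{lem-bound} therefore gives
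\[
h^i(Y',f^*F)=\deg(f)\,h^i(Y,F)+O(|F|^{N-1}).
\]
For the Frobenius morphism, this reads $h^i(Y,pF)=p^Nh^i(Y,F)+O(|F|^{N-1})$. Summing a geometric series, we see that $e^i(Y,F)=\lim_r p^{-rN}h^i(Y,p^rF)$ exists, and that
\begin{equation}\label{eq-limit}
h^i(Y,F)=e^i(Y,F)+O(|F|^{N-1}),\qquad e^i(Y',f^*F)=\deg(f)\,e^i(Y,F).
\end{equation}
Since $e^i(Y,pF)=p^Ne^i(Y,F)$, the function $e^i$ extends to $\Pic(Y)[1/p]$. We call an element of this group effective if it is the class of $p^{-r}E$ for an effective Cartier divisor $E$.

\subsection{Continuity}
We will compare line bundles on covers which vary with $n$. It is therefore important that the next estimate involves only intersection numbers.

\begin{lemma}\label{lem-cont}
Let $P_j\in\Pic(Y)[1/p]$ be nef and $H=\sum t_jP_j$. Let $F,F'$ be $\ZZ[1/p]$-linear combinations of the $P_j$, in which the coefficient of $P_j$ has absolute value at most $t_j$. Let $\Delta\in\Pic(Y)[1/p]$ be nef and effective, and assume that both classes $\Delta\pm(F'-F)$ are effective. Then
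\[
|e^i(Y,F')-e^i(Y,F)|\le3\,(H+\Delta)^{N-1}\cdot\Delta.
\]
\end{lemma}

\begin{proof}
We first show that if $E=F'-F$ is effective, then the left side is at most $H^{N-1}\cdot E$. After scaling by powers of $p$, we may assume that the $P_j$ and all coefficients are integral, and that $E$ is an effective Cartier divisor. Adding $E$ one copy at a time gives
\[
|h^i(mF')-h^i(mF)|\le\sum_{l=1}^m h^\bullet\bigl(\Ocal_E((m-l)F+lF')\bigr).
\]
By Lemma \ref{lem-bound}, this is at most $(H^{N-1}\cdot E)m^N+o(m^N)$, as required. In general, add $\Delta$ to the list of the $P_j$. Apply this case to the pairs $(F,F'+\Delta)$ and $(F',F'+\Delta)$, whose differences are at most $2\Delta$ and $\Delta$ respectively.
\end{proof}

Given line bundles $F_1,\dots,F_s$, choose a very ample $A$ such that all $A\pm F_j$ are very ample. Taking for $\Delta$ small multiples of $A$, we see that $(a_j)\mapsto e^i(Y,\sum a_jF_j)$ is Lipschitz on bounded subsets of $\ZZ[1/p]^s$. It thus extends continuously to $\RR^s$.

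\subsection{Perfect varieties}
A \emph{perfect variety} is the perfection $X$ of a variety $X_0$, which is called a model. One has $\Pic(X)=\Pic(X_0)[1/p]$. Morphisms, vector bundles and torsors under algebraic groups descend to suitable models; see \cite[\S3]{BS} and \cite[Appendix A]{Zh}. We use the words cover, finite, ample and nef for perfect varieties by passing to models. If $A$ is ample, then Serre vanishing gives
\begin{equation}\label{eq-serre}
H^1(X,A)=\varinjlim_r H^1(X_0,p^rA)=0.
\end{equation}

\section{Shtukas and Shimura varieties}

\subsection{Notation}
We write $\sigma$ for Frobenius on perfect rings and on their Witt vectors. An element of $W(R)$ is uniquely of the form $\sum p^j[a_j]$, and we call the $a_j$ its \emph{digits}.
\begin{itemize}
\item $G$ is a reductive $\ZZ_p$-group, embedded as a closed subgroup of $\GSp(\Lambda)$, where $\Lambda$ is a self-dual lattice of rank $2g$. The multiplier character is denoted by $c$.
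\item $B$ and $B^+$ are opposite Borel subgroups over $\ZZ_p$, with common torus $T$. The unipotent radical of $B^+$ is $U$, and its roots are called positive. There are $N$ of them.
\item $\mu$ is a dominant cocharacter of $T$ over $W(k)$. It has weights $0$ and $1$ on $\Lambda\otimes W(k)=\Lambda_0\oplus\Lambda_1$, and both summands are Lagrangian. All $\sigma$-conjugates of $\mu$ are dominant, and $\langle\alpha,\mu\rangle\in\{0,1\}$ for $\alpha>0$.
\item $P\supset B$ is the stabilizer of $\Lambda_0$, and $L$ is the centralizer of $\mu$. We put $B_L=B\cap L$ and $d=\dim G/P$, and assume $d\geq 1$.
\item The root homomorphisms $x_\alpha$ over $W(k)$ are chosen so that $\sigma(x_\alpha(y))=x_{\sigma\alpha}(\sigma y)$. This is possible because each root group is defined over the field of definition of its root.
\end{itemize}

\subsection{The functions $D^i$}\label{sec-D}
Let $X$ be a perfect variety of dimension $d$ with an $L$-torsor $\Ical$. Choose a model to which $\Ical$ descends, and compute on this model. Put $\Omega=\Ical\times^L\Lambda_1$, $\omega=\det\Omega$ and $\Flag(X)=\Ical/B_L$. The latter has dimension $N$, and carries the line bundles $\Lcal(\lambda)=\Ical\times^{B_L}\lambda$ for $\lambda\in X^*(T)$. For $L$-dominant $\lambda$, let $\Vcal(\lambda)$ be the direct image of $\Lcal(\lambda)$. By Kempf's vanishing theorem, these two sheaves have the same cohomology. If $(\omega^d)\ne0$, we define
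\[
D^i(X,\lambda)=\frac{e^i(\Flag(X),\Lcal(\lambda))}{(\omega^d)}.
\]
By \eqref{eq-limit}, this does not depend on the model, and does not change if $X$ is replaced by a cover. It extends to a continuous function on $X^*(T)_\RR$ satisfying $D^i(X,p\lambda)=p^ND^i(X,\lambda)$.

\subsection{Shtukas and chains}
Let $X$ be a perfect $k$-scheme. An \'etale torsor under $G(W(\Ocal_X))$ gives a locally free $W(\Ocal_X)$-module $M$ modeled on $\Lambda$. The trivializations of $M$ which come from the torsor are called \emph{frames}. A \emph{shtuka of type $\mu$} is such a torsor together with a map $\Phi\colon\sigma^*M\to M$ whose matrix lies, \'etale locally, in $G(W(\Ocal))\mu(p)G(W(\Ocal))$. Changing a frame $\xi$ to $h\xi$ changes this matrix to $h\Phi\sigma(h)^{-1}$. The frames mod $p$ in which the image of $\Phi$ is $\Lambda_0$ form a $P$-torsor. We obtain an $L$-torsor $\Ical$, for which $\Omega=M/\Phi(\sigma^*M)$.

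A \emph{chain of length $n$} is a module $M_0$ as above, with submodules $M_0\supset M_1\supset\dots\supset M_n$ which are given locally, in a frame of $M_0$, by
\[
M_j=a_1\cdots a_j(\Lambda\otimes W(\Ocal)),\qquad a_j\in G(W(\Ocal))\,\sigma^{j-n}(\mu(p))\,G(W(\Ocal)).
\]
Each $M_j$ inherits frames from $a_1\cdots a_j$, and $\Omega_j=M_{j-1}/M_j$ is a vector bundle of rank $g$. The last step has type $\mu$, so it defines an $L$-torsor with Hodge bundle $\Omega_n$. A shtuka gives a chain by
\[
M_j=(\sigma^{j+1-n})^*M,\qquad a_j=\sigma^{j-n}(\Phi).
\]
Its $L$-torsor is $\Ical$, and $\det\Omega_j=p^{j-n}\omega$.

\subsection{The varieties $Y_n$}
Chains with a given frame of $M_0$ are classified by a perfect variety $\Gr_n$, which is a tower of $n$ perfected flag bundles (\cite{Zh,BS}). For $Z=(Z_\alpha)$ in the perfection of $\mathbb A^d$, indexed by the roots with $\langle\alpha,\mu\rangle=1$, put
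\[
x(Z)=\prod_{\langle\alpha,\mu\rangle=1}x_\alpha([Z_\alpha]).
\]
The factors commute. We define $Y_n\subset\Gr_n$ as the closure of the family of chains
\begin{equation}\label{eq-Yn}
a_j=\sigma^{j-n}\bigl(x(Z)\mu(p)\bigr),\qquad 1\le j\le n.
\end{equation}
The lattice $M_1$ determines $Z$, so $Y_n$ is birational to the perfection of $\mathbb A^d$. We endow $Y_n$ with the $L$-torsor of the universal chain. Note that $Y_1$ is the perfection of $G/P$.

We will use the following consequence of the ampleness theorem of Bhatt--Scholze.

\begin{theorem}[{\cite[\S8]{BS}}]\label{thm-BS}
Let $W(\Ocal)^r=M_0\supset\dots\supset M_l$ be locally free $W(\Ocal)$-modules on a perfect variety, whose successive quotients are vector bundles. Then $\sum_j\det(M_{j-1}/M_j)$ is the pullback of an ample line bundle on the Witt vector affine Grassmannian. In particular, it is nef.
\end{theorem}

\subsection{Hodge-type Shimura varieties}\label{sec-shimura}
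Theorems 1 and 3 use only the following properties.

\begin{assumption}\label{assume}
$X$ is a perfect variety of dimension $d$ with a shtuka of type $\mu$, such that:
\begin{enumerate}
\item over an algebraic closure $K$ of the function field of $X$, there is a frame $\xi_0$ in which $\Phi=\mu(p)$;
\item $(\omega^d)>0$.
\end{enumerate}
\end{assumption}

We recall why the perfection of a component of $S$ satisfies this assumption, with $\Ical$ the torsor which defines the automorphic bundles. On the integral toroidal compactification, the de Rham cohomology of the universal abelian scheme extends to a filtered bundle $\Hcal$ with logarithmic connection. Its Hodge tensors define a $G$-torsor, and its $p$-adic completion is a logarithmic Dieudonn\'e crystal (\cite[\S1.3, \S4.3]{MP}). The tensors are horizontal and Frobenius-invariant, since this holds in the interior (\cite{Ki}).

Locally, choose a lift of Frobenius which raises the boundary coordinates to the $p$-th power. It determines a map to the Witt vectors of the perfection, along which we pull back $\Hcal$. The logarithmic connection glues these pullbacks. In a frame adapted to the Hodge filtration, strong divisibility shows that Frobenius has the form $h\,\sigma(\mu(p))$ with $h\in G(W(\Ocal))$. We thus obtain a shtuka of type $\sigma\mu$, and $h$ identifies its Levi torsor with the Frobenius pullback of the automorphic $L$-torsor. Its pullback by $\sigma^{-1}$ is the required shtuka. See \cite{In,MW} for more general extension results.

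Condition (1) holds by the results of Wortmann \cite[Theorems 1.1, 1.2 and \S7]{Wo}: the $\mu$-ordinary locus is dense, and the $\mu$-ordinary elements of the double coset of $\mu(p)$ form a single integral $\sigma$-conjugacy class, that of $\mu(p)$. Condition (2) holds because $\omega$ comes from an ample bundle on the minimal compactification.

\section{A normal form with small poles}

In this section $X$ satisfies Assumption \ref{assume}. All covers of $X$ have their function fields inside $K$.

\subsection{Local frames}\label{sec-local}
Choose a normal cover $X_1\to X$ such that $\xi_0$ mod $p$ is defined over its function field, and such that the rational section $B^+\xi_0$ of the flag bundle of $M/pM$ extends to $X_1$. This section is a $B^+$-torsor, hence is Zariski locally trivial. We can therefore cover $X_1$ by finitely many affine open sets $V$ carrying frames $\xi_V$, such that
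\[
\Xi_V=\xi_0\xi_V^{-1}\in G(W(K))
\]
reduces mod $p$ to an element of $B^+(K)$. Then $\Xi_V$ lies in the big cell, and we write
\[
\Xi_V=u_V\beta_V,\qquad u_V\in U(W(K)),\quad\beta_V\in B(W(K)).
\]
If $\Phi_V$ is the matrix of $\Phi$ in the frame $\xi_V$, then
\begin{equation}\label{eq-period}
\sigma(\Xi_V)=\mu(p)^{-1}\,\Xi_V\,\Phi_V.
\end{equation}

Fix a regular antidominant character $\chi_0$. The function $ub\mapsto\chi_0(b)$ on the big cell $UB$ extends to a function $f_0$ on $G_{W(k)}$, whose non-vanishing locus is the big cell. The first digit $\theta_V$ of $f_0(\Xi_V)$ is a nonzero rational function on $X_1$. Choose an effective ample divisor $\Delta_0$ on $X_1$ such that $\Delta_0|_V\ge\operatorname{div}(\theta_V)|_V$ for all $V$. None of these choices depends on $n$.

\subsection{Integrality of periods}

\begin{lemma}\label{lem-int}
Let $f$ be a regular function on $G_{W(k)}$ which is invariant under left translation by $U$. Then all digits of $f(\Xi_V)$ are integral over $\Ocal(V)$.
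\end{lemma}

\begin{proof}
We may assume that $f$ belongs to one of the modules
\[
I_\chi=\{f\mid f(tuh)=\chi(t)f(h)\text{ for }t\in T,\ u\in U,\ h\in G\}.
\]
This is a finite free $W(k)$-module, on which $G$ acts by right translation. Restriction to the unipotent radical of $B$ shows that each weight of $I_\chi$ is $\chi$ plus a sum of positive roots. Hence the weights of $\mu$ on $I_\chi$ are at least $\langle\chi,\mu\rangle$.

Let $v$ be a real valuation of $K$ whose valuation ring $O$ contains $\Ocal(V)$, and let $r\ge1$. Let $s_\chi\ge0$ be minimal such that the first $r$ digits of $f(\Xi_V)$ have valuation at least $-s_\chi$ for all $f\in I_\chi$. It is finite since $I_\chi$ is finitely generated, and the same bound holds for $f\in I_\chi\otimes W(O)$.

We have $\Phi_V\in G(W(O))\mu(p)G(W(O))$. So for $f\in I_\chi$, the function $f'(h)=p^{-\langle\chi,\mu\rangle}f(h\Phi_V)$ lies in $I_\chi\otimes W(O)$. By \eqref{eq-period},
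\[
\sigma\bigl((\sigma^{-1}f)(\Xi_V)\bigr)=f(\sigma\Xi_V)=f'(\Xi_V).
\]
Therefore $p\,s_{\sigma^{-1}\chi}\le s_\chi$. The $\sigma$-orbit of $\chi$ is finite, so $s_\chi=0$. As $v$ and $r$ were arbitrary, the lemma follows.
\end{proof}

\subsection{A global frame}
Let $X'$ be a finite normal cover of $X_1$, and let $s\geq 1$ be an integer. Denote by $\Wcal_r(s)$ the sheaf on $X'$ of Witt vectors of length $r$ whose digits are sections of $\Ocal(s\Delta_0)$. If $t$ is a local equation of $\Delta_0$, then $\Wcal_r(s)=[t]^{-s}W_r(\Ocal)$. So it is a sheaf of groups, and
\[
\Wcal_r(s)\Wcal_r(s')\subset\Wcal_r(s+s'),\qquad\sigma\Wcal_r(s)=\Wcal_r(ps).
\]
It is a successive extension of copies of the ample line bundle $\Ocal(s\Delta_0)$. By \eqref{eq-serre},
\begin{equation}\label{eq-H1}
H^1(X',\Wcal_r(s))=0.
\end{equation}

The following constructions, and the cover $X'$, depend on $n$. We call a Witt vector or a matrix \emph{moderate} mod $p^r$ on an open set if its entries are sections of $\Wcal_r(Cn)$, with $C$ independent of $n$. This property is preserved by $\sigma$, and by any fixed morphism of affine $W(k)$-schemes of finite type. In particular, it is preserved by multiplication and inversion in $G$, and by passage between the matrix entries and the root coordinates of an element of $U$. We will apply such operations a number of times which does not depend on $n$. We continue to write $V$ for the preimage of $V$ in $X'$.

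Let $U_h\subset U$ be the product of the root groups of height at least $h$. The quotient $U_h/U_{h+1}$ is a vector group, and is central in $U/U_{h+1}$.

\begin{lemma}\label{lem-global}
For each $n$, there exist a finite normal cover $X'\to X_1$ and a frame $\eta\in U(W(K))\,\xi_0$, such that $\eta\xi_V^{-1}$ is moderate mod $p^{n+1}$ on $V$ for every $V$.
\end{lemma}

\begin{proof}
Take $X'$ such that $\xi_0$ mod $p^{n+1}$ is defined over its function field, and work mod $p^{n+1}$. By Lemma \ref{lem-int}, we have $f_0(\Xi_V)=[\theta_V]+py$ with $y$ regular on $V$. The geometric series shows that $f_0(\Xi_V)^{-1}$ is a section of $\Wcal_{n+1}(n+1)$. The matrix entries of the projection $UB\to B$ have the form $f/f_0^m$, where $f$ is regular on $G$ and left $U$-invariant. By Lemma \ref{lem-int} again, $\beta_V$ is moderate on $V$.

Put $\eta_V=\beta_V\xi_V=u_V^{-1}\xi_0$. The cocycle
\[
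\eta_V\eta_{V'}^{-1}=u_V^{-1}u_{V'}=\beta_V(\xi_V\xi_{V'}^{-1})\beta_{V'}^{-1}
\]
takes values in $U$, and is moderate on $V\cap V'$. Suppose that it takes values in $U_h$. Its coordinates of height $h$ are then additive cocycles in some $\Wcal_{n+1}(Cn)$. By \eqref{eq-H1}, they are coboundaries in the same sheaf. Hence, after multiplying each $\eta_V$ by an element of $U_h$ which is moderate on $V$, the cocycle is moderate with values in $U_{h+1}$. After at most $N$ steps, all $\eta_V$ agree mod $p^{n+1}$. Take for $\eta$ a lift of their common value to $U(W(K))\,\xi_0$.
\end{proof}

\subsection{The normal form}

\begin{proposition}\label{prop-normal}
For each $n$, there exist a finite normal cover $X'\to X_1$, a tuple $Z$ of rational functions on $X'$ and a frame $\eta$ over $K$ with the following properties.
\begin{enumerate}
\item For every $V$, the matrix $\eta\xi_V^{-1}$ is moderate mod $p^n$ on $V$.
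\item The matrix of $\Phi$ in the frame $\eta$ is $R\,\mu(p)$, where $R\in U(W(K))$ and $R\equiv x(Z)$ mod $p^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\mu$ is dominant, $\psi(u)=\mu(p)\sigma(u)\mu(p)^{-1}$ defines an endomorphism of $U(W(K))$, which preserves each $U_h$. In the frame $\eta=u\xi_0$ of Lemma \ref{lem-global}, the matrix of $\Phi$ is $R\mu(p)$ with $R=u\psi(u)^{-1}\in U(W(K))$. We have
\[
pR=(\eta\xi_V^{-1})\cdot\Phi_V\cdot\sigma(\eta\xi_V^{-1})^{-1}\cdot p\mu(p)^{-1},
\]
and the matrix $p\mu(p)^{-1}$ is integral. Hence $pR$ is moderate mod $p^{n+1}$ on each $V$, so $R$ is moderate mod $p^n$ on all of $X'$.

We now work mod $p^n$. Replacing $\eta$ by $w\eta$, with $w\in U$, replaces $R$ by $wR\psi(w)^{-1}$. Suppose that $R=x(Z)R'$, where $R'\in U_h$, where $Z$ is supported on the roots of height less than $h$, and where both factors are moderate. This holds for $h=1$. To pass to $h+1$, we look for a moderate element $w=\prod x_\alpha(w_\alpha)$, the product being over the roots of height $h$, such that
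\begin{equation}\label{eq-layer}
R'_\alpha+w_\alpha=
\begin{cases}
\sigma(w_{\sigma^{-1}\alpha})&\text{if }\langle\alpha,\mu\rangle=0,\\
[Z_\alpha]+p\,\sigma(w_{\sigma^{-1}\alpha})&\text{if }\langle\alpha,\mu\rangle=1,
\end{cases}
\end{equation}
for suitable $Z_\alpha$. Here the $R'_\alpha$ are the coordinates of $R'$ of height $h$.

Let $w_{\alpha,j}$, for $0\le j<n$, be the digits of $w_\alpha$. Consider the system
\begin{equation}\label{eq-digits}
(w_{\sigma^{-1}\alpha,j})^p=\text{the digit of index }j+\langle\alpha,\mu\rangle\text{ of }R'_\alpha+w_\alpha,
\end{equation}
where the right side is taken to be $0$ if the index is $n$. A solution gives \eqref{eq-layer}, with $Z_\alpha$ the digit of index $0$ of $R'_\alpha+w_\alpha$.

A digit of a sum is a polynomial in $p$-power roots of the digits of the summands, homogeneous of degree one. Substitute $w_{\alpha,j}=y_{\alpha,j}^q$ for a large power $q$ of $p$. Then \eqref{eq-digits} expresses each $y_{\alpha,j}^{pq}$ as a polynomial of degree at most $q$ in the unknowns. Such a system defines a nonzero finite $K$-algebra, so it has a solution. We enlarge $X'$ so that this solution is rational on $X'$.

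Let $v$ be a real valuation of $K$. Let $a$ be the maximum of $-v$ on the $w_{\alpha,j}$, and $b$ its maximum on the digits of the $R'_\alpha$. By homogeneity, \eqref{eq-digits} gives $pa\le\max(a,b)$. Hence $a\le\max(0,b/p)$. Since $X'$ is normal, $w$ is moderate, and so are the new $[Z_\alpha]$ and the new $R$. This completes the induction, which ends after at most $N$ steps.
\end{proof}

\subsection{The map to $Y_n$}
We can now prove Theorem 3, in a slightly more precise form.

\begin{theorem}\label{thm-map}
There is an effective ample divisor $\Delta$ on $X_1$ such that for each $n$, there are a cover $X'\to X_1$ and a morphism $\varphi\colon X'\to Y_n$ with the following property. Let $\Omega_j$ be the bundles of the chain of the shtuka, and $\Omega'_j$ those pulled back from $Y_n$. Their generic fibers can be identified in such a way that
\[
\Omega_j(-np^{-n}\Delta)\subset\Omega'_j\subset\Omega_j(np^{-n}\Delta),\qquad1\le j\le n.
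\]
For $j=n$, the identification comes from an isomorphism of $L$-torsors at the generic point.
\end{theorem}

\begin{proof}
Take $\eta$, $R$ and $Z$ as in Proposition \ref{prop-normal}. In the frame $\sigma^{1-n}(\eta)$ of $M_0$, the chain of the shtuka over $K$ is given by $a_j=\sigma^{j-n}(R\mu(p))$. Put $\pi_j=\prod_{l=1}^{j}\sigma^{l-n}(\mu(p))$. Then
\[
a_1\cdots a_j=v_j\pi_j,\qquad\text{where}\quad v_j=\prod_{l=1}^j\pi_{l-1}\,\sigma^{l-n}(R)\,\pi_{l-1}^{-1}.
\]
Each $\pi_l$ is the value at $p$ of a dominant cocharacter. So $v_j$ lies in $U(W(K))$, and $v_j$ mod $p^n$ depends only on $R$ mod $p^n$. As $\pi_j\Lambda\supset p^n\Lambda$, the lattices $M_j$ over $K$ coincide with those of \eqref{eq-Yn}.

The element $v_n\pi_{n-1}=a_1\cdots a_{n-1}R$ gives a frame of $M_{n-1}$ in which $M_n=\mu(p)\Lambda$. It therefore trivializes the $L$-torsor. The resulting basis of $M_{n-1}/M_n$ depends only on $v_n$ mod $p^n$. We identify the two $L$-torsors over $K$ by means of the trivializations obtained from $R$ and from $x(Z)$. This is compatible with the equality of the quotients $M_{n-1}/M_n$.

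Replace $X'$ by a cover on which this identification is rational, and on which $Z$ defines a morphism $\varphi$ to $Y_n$. Let $M'_\bullet$ be the chain pulled back from $Y_n$. Mod $p^n$, the digits of the entries of $\sigma^{1-n}(\eta\xi_V^{-1})^{\pm1}$ have poles bounded by $Cnp^{1-n}\Delta_0$, for an integer $C$ independent of $n$. Put $\Delta=Cp\,\Delta_0$, and let $t$ be a local equation of $np^{-n}\Delta$. Inside the common generic fiber, we then have
\[
[t]\,(M_0/p^n)\subset M'_0/p^n,\qquad[t]\,(M'_0/p^n)\subset M_0/p^n.
\]
The sheaf $M_0/M_{j-1}$ is a successive extension of vector bundles, so it embeds in its generic fiber. Hence $M_{j-1}/p^nM_0$ is the intersection of its own generic fiber with $M_0/p^n$. The same holds for $M'_\bullet$. Intersecting the two inclusions with this common generic fiber, and projecting to that of $\Omega_j$, we find $t\,\Omega_j\subset\Omega'_j$ and $t\,\Omega'_j\subset\Omega_j$.
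\end{proof}

\section{Main results}

\subsection{The dimension formula}

\begin{theorem}\label{thm-main}
Let $X$ satisfy Assumption \ref{assume}. There is a constant $C$ such that for all large $n$, one has $(\omega^d)_{Y_n}>0$ and
\[
|D^i(X,\lambda)-D^i(Y_n,\lambda)|\le C\,np^{-n}|\lambda|^N\qquad\text{for all }i\geq 0,\ \lambda\in X^*(T)_\RR.
\]
\end{theorem}

\begin{proof}
We write $C$ for constants independent of $n$ and $\lambda$, and put $\varepsilon=np^{-n}$. By continuity and homogeneity under $p$, we may take $\lambda\in X^*(T)$.

The multiplier of $\Phi$ is $p$ times a unit, so the line bundle $\Lcal(c)$ on $X$ is killed by $p-1$. For a similar reason, it is trivial on $Y_n$. Replacing $X$ by a cover, we may assume that $\Lcal(c)$ is trivial on $X$, and then that $X=X_1$.

Choose a full $B_L$-stable flag in $\Lambda_1\otimes k$. On $\Flag(X)$ it defines quotients of $\Omega$ of rank $j=1,\dots,g$, whose determinants we denote by $\delta_j$. The weights of $\Lambda_1$ and $c$ generate $X^*(T)$, because $T$ acts faithfully on $\Lambda$. Hence $\Lcal(\lambda)=\sum a_j\delta_j$ for integers $|a_j|\le C|\lambda|$, and the same formula holds on $\Flag(Y_n)$. Fix an ample class $A$ on $\Flag(X)$ such that $A-\Delta$ and all $A\pm\delta_j$ are nef.

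Let $X'$ and $\varphi$ be given by Theorem \ref{thm-map}. Pass to models, and let $q$ be the degree of $X'\to X$. The pullbacks of $\Flag(X)$ and $\Flag(Y_n)$ to $X'$ have the same generic fiber. Let $\Gamma$ be the closure of the graph of this identification; it is birational to both. Let $\delta'_j$ and $\Lcal'(\lambda)$ be the classes on $\Gamma$ which come from $\Flag(Y_n)$. The inclusions of Theorem \ref{thm-map} pass to quotients, so the classes
\begin{equation}\label{eq-close}
g\varepsilon\Delta\pm(\delta'_j-\delta_j)\qquad\text{and}\qquad g\varepsilon\Delta\pm(\det\Omega'_l-p^{l-n}\omega)
\end{equation}
are effective.

Next, we write all classes as differences of nef classes of bounded size. Put $\delta_0=\delta'_0=0$ and
\[
Q_j=\delta'_j+\sum_{l<n}\det\Omega'_l,\qquad0\le j\le g.
\]
These classes are nef by Theorem \ref{thm-BS}. We have $\delta'_j=Q_j-Q_0$ and $\delta_j=(A+\delta_j)-A$. Write $F\preccurlyeq F'$ if $F'-F$ is pseudo-effective. Since $\omega=\delta_g$ and $n\varepsilon$ is bounded, \eqref{eq-close} gives
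\[
Q_j\preccurlyeq\delta_j+\sum_{l<n}p^{l-n}\omega+ng\varepsilon\Delta\preccurlyeq CA.
\]
Intersection products of nef classes are monotone for $\preccurlyeq$. Apply Lemma \ref{lem-cont} on $\Gamma$, with the nef classes $A$, $A+\delta_j$, $Q_j$, and with $g\varepsilon(\sum|a_j|)\Delta$ in the role of $\Delta$. We obtain
\begin{equation}\label{eq-num}
\bigl|e^i(\Gamma,\Lcal'(\lambda))-q\,e^i(\Flag(X),\Lcal(\lambda))\bigr|\le C\varepsilon|\lambda|^N\,q\,(A^N)_{\Flag(X)}.
\end{equation}

It remains to compare the denominators. On $X'$, put $\omega'=\det\Omega'_n=Q_g-Q_0$. As above, $\omega$ and $\omega'$ are differences of nef classes bounded by a fixed ample class of $X$. Expand $\omega'^d-\omega^d=(\omega'-\omega)\sum_l\omega^l\omega'^{d-1-l}$ into products of $\omega'-\omega$ with these nef classes. By \eqref{eq-close}, we find
\begin{equation}\label{eq-den}
|(\omega'^d)_{X'}-q\,(\omega^d)_X|\le C\varepsilon q.
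\end{equation}
For large $n$, it follows that $(\omega'^d)_{X'}\ge\frac12q(\omega^d)_X>0$. Hence $\varphi$ is a cover and $(\omega^d)_{Y_n}>0$. By \eqref{eq-limit}, $D^i(Y_n,\lambda)=e^i(\Gamma,\Lcal'(\lambda))/(\omega'^d)_{X'}$. The result follows from \eqref{eq-num} and \eqref{eq-den}, since $e^i(\Flag(X),\Lcal(\lambda))\le C|\lambda|^N$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
By Theorem \ref{thm-main}, the functions $D^i(Y_n,\cdot)$ converge at the stated rate, and their limit equals $D^i(X,\cdot)$ for every component $X$ of $S$. Apply the first formula of \eqref{eq-limit} to the flag space of each component, and add up.
\end{proof}

\begin{rmk}\label{rmk-cone}
In degree zero, $N!\,e^0$ is the usual volume of a line bundle. So $D^0_{G,\mu}$ is homogeneous of degree $N$, and is positive exactly where $\Lcal(\lambda)$ is big. Bigness is an open condition, the sum of a big and an effective class is big, and some $\Lcal(\lambda)$ is big since $\omega$ is. Hence $\{D^0_{G,\mu}>0\}$ is the interior of the cone spanned by the weights of nonzero forms on a component of $S$. In the Siegel case, this is the interior of the zip cone by \cite[Theorem 1]{Ko}.
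\end{rmk}

\subsection{Siegel modular varieties}\label{sec-siegel}
From now on $G=\GSp_{2g}$ with $g\ge2$, so that $N=g^2$. Let $X$ be a component of $S$ itself, rather than its perfection. Let $x_1,\dots,x_g$ be the classes of the graded pieces of $\Omega$ on $\Flag(X)$, where $x_1$ is the quotient line and $x_g$ is the subline. Then $\Lcal(\lambda)=\lambda\cdot x=\sum k_ix_i$. The de Rham bundle $\Hcal$ is an extension of $\Omega^\vee$ by $\Omega$. Its quotient by the conjugate filtration is the Frobenius pullback $\Omega^{(p)}$.

\begin{lemma}\label{lem-nef}
Let $p\ge g$. If $k_1\ge\dots\ge k_g$ and $(p-g+1)k_g\ge\sum_i(k_i-k_g)$, then $\sum k_ix_i$ is nef.
\end{lemma}

\begin{proof}
Consider a smooth projective curve mapping to $X$. Let $m_-$ and $m_+$ be the limits of $p^{-r}$ times the smallest and the largest slope of $\Omega^{(p^r)}$ on this curve. The two descriptions of $\Hcal$ give $pm_-\ge\min(m_-,-m_+)$. If $m_-<0$, it follows that
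\[
pm_-\ge-m_+\ge(g-1)m_--\deg\omega.
\]
As $\omega$ is nef, we have $m_-\ge-\deg\omega/(p-g+1)$ in all cases. So the twist of $\Omega$ by $\omega/(p-g+1)$ is nef. Hence so are the determinants $x_1+\dots+x_j+j\omega/(p-g+1)$ of its quotients. The class in the statement is a non-negative combination of these and of $\omega$.
\end{proof}

We also need proportionality for Chern numbers, and recall the argument of \cite{vdG,WZ}. The bundle $\Hcal$ has Chern roots $\pm x_i$, and also $\pm px_i$. So every Weyl-invariant homogeneous polynomial of positive degree in $x$ vanishes in the rational Chow ring. The coinvariant algebra has dimension one in degree $N$. Hence, for polynomials $f$ of degree $N$,
\begin{equation}\label{eq-prop}
\int_{\Flag(X)}f(x)=\rho\int_{G/B}f(x),\qquad\text{where }\rho=\frac{(\omega^d)_X}{(\omega^d)_{G/P}}.
\end{equation}

Let $J$ be the variety of flags of quotients of $k^{2g}$ of ranks $1,\dots,g-1$ with coisotropic kernels. It is an iterated projective bundle of dimension $N-1$, with tautological classes $y_1,\dots,y_{g-1}$. The map $G/B\to J$ is a $\mathbb P^1$-bundle. It pulls $y_i$ back to $x_i$, and $x_g$ has degree one on its fibers. So if $f$ is a homogeneous polynomial in $x_1,\dots,x_{g-1}$, then
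\begin{equation}\label{eq-fiber}
\int_{G/B}f=0\quad(\deg f=N),\qquad\int_{G/B}x_gf=\int_Jf(y)\quad(\deg f=N-1).
\end{equation}

On $\Flag(X)$, the flag of $\Omega$ determines a full symplectic flag of $\Hcal$ whose first step is $x_g$. Let $B'\subset\Sp_{2g}$ be the stabilizer of the corresponding standard flag. The quotients of $\Omega^{(p)}$ give a second flag, of type $J$. Together they define a morphism
\[
\zeta\colon\Flag(X)\to[B'\backslash J],\qquad\zeta^*y_i=px_i,
\]
under which a character $\chi$ of $B'$ pulls back to $\chi\cdot x$. This morphism is smooth. Indeed, the map from $X$ to the stack of $G$-zips is smooth (\cite[Theorem 1.2]{An}), and so is the map from the stack of $G$-zip flags to $[B\backslash G/B]$ (\cite[\S2]{GK2}).

\subsection{Proof of Theorem 2}
We cut down the linear system of $\lambda_0$ on $J$ until it becomes nef after twisting, and then show that the part removed does not contribute. We use freely that $\vol^{1/N}$ is concave on the big cone (\cite[Corollary 4.12]{LM}).

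\subsubsection*{The classes $P_\tau$}
Put $A_0=\sum_{i<g}k_iy_i$, which is ample on $J$, and $V_m=H^0(J,mA_0)$. The weights of $V_m$ are given by Weyl's character formula. Let $V_m^{\ge s}$ be the sum of the weight spaces with $\chi_g\ge s$. It is stable under $B'$.

For rational $\tau\in[-k_1,k_1)$, the algebra $\bigoplus_mV_m^{\ge m\tau}$ is finitely generated. For sufficiently divisible $m$, let $J_\tau\to J$ be the blow-up of the base ideal of $V_m^{\ge m\tau}$. Let $mP_\tau$ be the $B'$-equivariant line bundle on $J_\tau$ generated by these sections. Then $P_{-k_1}=A_0$. Since $V_m^{\ge s}V_{m'}^{\ge s'}\subset V_{m+m'}^{\ge s+s'}$, the family $P_\tau$ is decreasing and concave in $\tau$, for the order given by effective divisors on common blow-ups.

We claim that $H^0(J_\tau,mP_\tau)=V_m^{\ge m\tau}$ for large divisible $m$. Take an extremal weight vector in $V_1$ with $\chi_g=-k_1$. On its non-vanishing locus, which is affine, all weights of regular functions have $\chi_g\ge0$. Hence a global section which lies in the subsheaf generated by $V_m^{\ge m\tau}$ belongs to $V_m^{\ge m\tau}$. This proves the claim.

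Put $v_0=(A_0^{N-1})$. The Riemann--Roch theorem and its equivariant version, applied to the dimension and to the sum of the weights of $V_m^{\ge m\tau}$, give
\begin{equation}\label{eq-RR}
(P_\tau^{N-1})=v_0\int_{s\ge\tau}d\nu,\qquad\Bigl(\text{coefficient of $x_g$ in }\int^{B'}_{J_\tau}P_\tau^N\Bigr)=Nv_0\int_{s\ge\tau}s\,d\nu.
\end{equation}
Here the equivariant integral is a linear form in $x$.

Write the equivariant push-forward of $P_\tau^j$ to $J$ as a homogeneous polynomial $f_j(x,y)$ of degree $j$. For fixed $\tau$, the whole construction can be made over $\QQ$ and spread out. So the same polynomials $f_j$ serve for all large $p$. Write
\[
f_N(x,y)=f_N(0,y)+\sum_ix_if_{N,i}(y)+(\text{terms of degree at least $2$ in }x).
\]
The equivariant integral of $f_N(0,y)$ is a Weyl-invariant linear form, hence is zero. That of the last terms vanishes for degree reasons. So the second quantity in \eqref{eq-RR} equals $\int_Jf_{N,g}(y)$, while the first equals $\int_Jf_{N-1}(0,y)$.

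\subsubsection*{The volume in the nef range}
Assume for now that $\kappa>-k_1$. Let $\Pi$ be the convex hull of the Weyl orbit of $\lambda_0$, and let $e_g=(0,\dots,0,1)$. Fix $a>0$ such that $a\lambda_0+\kappa e_g+\chi$ is $L$-dominant for all $\chi\in\Pi$. On the pullback of $J_\tau$ by $\zeta$, which is a blow-up of $\Flag(X)$, define for $p>a$
\[
Q_\tau=(1-a/p)\,\zeta^*P_\tau+(a\lambda_0+\kappa e_g)\cdot x.
\]
Then $Q_{-k_1}=\Lcal(p\lambda_0+\kappa e_g)$ is the class whose volume we want.

Suppose that $\tau>-\kappa$. The bundle attached to $V_m^{\ge m\tau}$ generates $m\zeta^*P_\tau$. It is filtered by line bundles $m\chi\cdot x$ with $\chi\in\Pi$ and $\chi_g\ge\tau$. The weights $(1-a/p)\chi+a\lambda_0+\kappa e_g$ are $L$-dominant and bounded, and for large $p$ their last coordinate is at least $(\kappa+\tau)/2$. By Lemma \ref{lem-nef}, they are nef for large $p$. Nefness of twisted bundles passes to extensions and quotients, so $Q_\tau$ is nef.

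As $\zeta$ is flat, we deduce
\[
\vol(Q_\tau)=\sum_j\binom Nj(1-a/p)^j\int_{\Flag(X)}f_j(x,px)\,\bigl((a\lambda_0+\kappa e_g)\cdot x\bigr)^{N-j}.
\]
By \eqref{eq-prop} and \eqref{eq-fiber}, the term $f_N(0,px)$ contributes zero. The terms of degree $N-1$ in $y$ come from $j=N$ and $j=N-1$, and among them only the multiples of $x_g$ contribute. By \eqref{eq-RR}, we obtain
\begin{equation}\label{eq-nefvol}
\rho^{-1}\vol(Q_\tau)=p^{N-1}Nv_0\int_{s\ge\tau}(\kappa+s)\,d\nu+O(p^{N-2})\qquad(\tau>-\kappa).
\end{equation}

\subsubsection*{Removing the cut}
Put
\[
F_p(\tau)=\bigl(\rho^{-1}p^{1-N}\vol(Q_\tau)\bigr)^{1/N},\qquad F(\tau)=\Bigl(Nv_0\int_{s\ge\tau}(\kappa+s)\,d\nu\Bigr)^{1/N}.
\]
We claim that $F_p(-k_1)\to F(-\kappa)$. If $\kappa>k_1$, this is \eqref{eq-nefvol} for $\tau=-k_1$. Otherwise, take rational numbers $-\kappa<\tau<\tau'<k_1$. For large $p$, the class $Q_{\tau'}$ is big by \eqref{eq-nefvol}, hence so are $Q_\tau$ and $Q_{-k_1}$. Monotonicity and concavity give
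\[
F_p(\tau)\le F_p(-k_1)\le F_p(\tau)+(\tau+k_1)\,\frac{F_p(\tau)-F_p(\tau')}{\tau'-\tau}.
\]
Let $p\to\infty$, then $\tau\to-\kappa$, and finally $\tau'\to-\kappa$. We have $F(-\kappa)>0$, and the right derivative of $F$ at $-\kappa$ is zero because the integrand vanishes there. The claim follows.

By homogeneity, $p\,D^0_p(\lambda_0+\kappa e_g/p)=F_p(-k_1)^N/(N!\,(\omega^d)_{G/P})$. On the other hand,
\[
D_\CC(\lambda)=\frac{1}{N!\,(\omega^d)_{G/P}}\int_{G/B}(\lambda\cdot x)^N,\qquad\text{so}\qquad\frac{\partial D_\CC}{\partial k_g}(\lambda_0)=\frac{Nv_0}{N!\,(\omega^d)_{G/P}}
\]
by \eqref{eq-fiber}. This proves Theorem 2 for $\kappa>-k_1$.

Finally, let $\kappa\le-k_1<\kappa'<\kappa''$. For large $p$, the volume at $\kappa'$ is smaller than the volume at $\kappa''$, by the case just treated. By concavity, the volume at $\kappa$ is then at most the volume at $\kappa'$. Letting $\kappa'\to-k_1$, we see that the limit at $\kappa$ is zero. This completes the proof.\qed

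\subsection{The cases $g=2$ and $g=3$}
For $g=2$ we have $J=\mathbb P^3$, and $\nu$ has density $\frac32k_1^{-3}(k_1-|s|)^2$ on $[-k_1,k_1]$. Moreover $D_\CC=\frac1{12}k_1k_2(k_1^2-k_2^2)$. Theorem 2 becomes
\[
\lim_{p\to\infty}p\,D^0_p(k_1,\kappa/p)=\frac{k_1^3\max(\kappa,0)}{12}+\frac{\max(k_1-|\kappa|,0)^4}{96}.
\]
The first term counts the reductions of forms of characteristic zero. The second counts the forms which do not lift.

For $g=3$, the first condition of \cite[Theorem 2]{Ko} says, in our convention, that nonzero forms satisfy $p^2k_3+pk_1+k_2\ge0$. For $k_3=\kappa/p$, this reads $\kappa\ge-k_1-k_2/p$. It agrees with the threshold $\kappa=-k_1$ at which the limit in Theorem 2 becomes positive.

\end{document}
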